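# The pointwise ergodic theorem for all contractions of $L_p$, $p\ne2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every linear contraction of $L_p$, $1<p<\infty$, $p\neq2$, satisfies the dominated and pointwise ergodic theorems. Thus positivity can be removed from Akcoglu's theorem, except at $p=2$, where this is known to be impossible. We also prove that every contraction semigroup on $L_p$ has a bounded $H^\infty$-calculus. In contrast, for each $p\ne2$ we construct an analytic contraction semigroup on $L_p$ without maximal regularity.

## 1. Introduction

Throughout, $1<p<\infty$ and $L_p$ is the complex Lebesgue space of a $\sigma$-finite measure space $\Omega$. Real operators complexify with the same norm. Put $M_n(T)=\frac1n\sum_{k=0}^{n-1}T^k$.

Ionescu Tulcea [IT] proved the dominated ergodic theorem for invertible isometries of $L_p$, $p\neq2$. Akcoglu [Ak] proved it for positive contractions. It therefore holds for *contractively regular* operators, that is, operators dominated by a positive contraction. Akcoglu's theorem was recently extended to positive contractions of noncommutative $L_p$-spaces [NC].

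The pointwise ergodic theorem fails for some contractions of $L_2$ (Burkholder [Bu]), and for some power-bounded operators on each $L_p$ (Feder [Fe], Assani [As]). To our knowledge, the case of general contractions with $p\ne2$ has remained open. Akcoglu's method cannot reach it, because for $p\neq 2$ only contractively regular operators dilate to invertible $L_p$-isometries [Pe].

**Theorem A.** *Let $p\neq2$. There is $C_p<\infty$ such that, for every linear contraction $T$ of $L_p$ and every $f\in L_p$,*
$$\Big\|\sup_{n\ge1}|M_n(T)f|\Big\|_p\le C_p\|f\|_p,$$
*and $M_n(T)f$ converges almost everywhere. For every contraction $C_0$-semigroup $(T_t)$ on $L_p$, the averages $\mathcal M_tf=\frac1t\int_0^tT_sf\,ds$ satisfy the same maximal inequality. They converge almost everywhere as $t\to0$ and as $t\to\infty$.*

Let $\Sigma_\sigma=\{z\ne0:|\arg z|<\sigma\}$. Let $H_0^\infty(\Sigma_\sigma)$ consist of the bounded holomorphic functions on $\Sigma_\sigma$ with power decay at $0$ and $\infty$.

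**Theorem B.** *If $-A$ generates a contraction $C_0$-semigroup on $L_p$ and $\pi/2<\sigma<\pi$, then*
$$\|\phi(A)\|\le C_{p,\sigma}\sup_{\Sigma_\sigma}|\phi|,\qquad \phi\in H_0^\infty(\Sigma_\sigma).$$

For $p=2$ this follows from von Neumann's inequality. For contractively regular semigroups it follows from dilation and transference, by work of Coifman–Weiss, Duong, Fendler and Hieber–Prüss; see [HNVW, Chapter 10]. The general case is Problem 3 in Fackler's survey [F1].

Stein [S1] initiated the study of $\sup_n|T^nf|$. Le Merdy and Xu [LX] bounded it for contractively regular Ritt operators. Palai and Ray [PR] extended this to contractively regular operators satisfying the condition (1.1) below. For $p>2$ we remove regularity.

**Corollary C.** *Let $p>2$, let $\xi_1,\dots,\xi_N$ be distinct unimodular numbers, and let $T$ be a contraction of $L_p$ with*
$$\sup_n n\Big\|T^n\prod_{i=1}^N(I-\bar\xi_iT)\Big\|<\infty.\tag{1.1}$$
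*Then $\|\sup_n|T^nf|\|_p\le C(T)\|f\|_p$.*

We do not settle Corollary C for $p<2$.

Weis proved that bounded analytic semigroups of positive contractions on $L_p$ have maximal regularity [W2]. Here positivity cannot be removed.

**Theorem D.** *For each $p\ne2$ there is a bounded analytic semigroup $(e^{-tA})$ on $L_p[0,1]$, contractive for $t\geq0$, without maximal regularity. Its negative generator $A$ has sectoriality angle less than $\pi/2$ and $H^\infty$-angle exactly $\pi/2$.*

Without contractivity, failure of maximal regularity is due to Kalton and Lancien [KL]. The contractive case is recorded as open in [F2, Remark 4.9], even for uniformly convex UMD spaces.

**Method.** For $p\neq2$, a contraction almost commutes with nonlinear homogeneous maps, with an error controlled by its loss of norm (§2). This is a quantitative relative of Ando's theorem on contractive projections [An]. It lets us construct an auxiliary martingale that controls the maximum of a lacunary sequence of resolvent averages (§3). Sections 4–6 pass from these averages to Theorems A and B.

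From now on $p\neq2$.

## 2. Contractions almost commute with nonlinear maps

We write $\|\cdot\|$ for the norm of $L_p$ or $L_p(\mathbb C^n)$, with $\mathbb C^n$ Euclidean. Operators act coordinatewise. Gradients refer to the real inner product $\xi\cdot h=\operatorname{Re}\sum\xi_i\bar h_i$. Unless indicated otherwise, constants depend only on $p$ and on fixed auxiliary functions.

We use the shifted power functions of [DE]:
$$\psi_a(s)=(a+s)^{p-2}s,\qquad \varphi_a(s)=s\psi_a(s)\qquad(a,s\ge0),$$
with $\psi_0(0)=0$. A vector in place of $a$ or $s$ stands for its length. The function $\psi_a$ is increasing, $\varphi_a(2s)\lesssim\varphi_a(s)$, and $\varphi_a(s)\approx\varphi_b(s)$ when $|a-b|\le s$. Hence, for $0\le\lambda\le1$,
$$\varphi_a(\lambda s)\le\lambda\varphi_a(s),\quad \varphi_a(s+t)\lesssim\varphi_a(s)+\varphi_a(t),\quad \varphi_b(s)\lesssim\varphi_a(s)+\varphi_a(|a-b|).\tag{2.1}$$
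Separating the cases $t\le\lambda s$ and $t>\lambda s$ gives $\psi_a(s)t\le\lambda\varphi_a(s)+\lambda\varphi_a(t/\lambda)$. Thus, for every $\eta>0$,
$$\psi_a(s)t\le\eta\varphi_a(s)+C_\eta\varphi_b(t)\qquad\text{if }|a-b|\le s.\tag{2.2}$$

Let $\mathcal H_p$ be the class of real functions $U$ on $\mathbb C^n$ that are smooth off $0$ and satisfy $U(\lambda\xi)=|\lambda|^pU(\xi)$ for $\lambda\in\mathbb C$. Put $J(\xi)=|\xi|^{p-2}\xi$. Both $\int_0^1|\xi+sh|^{p-2}ds$ and $\int_0^1(1-s)|\xi+sh|^{p-2}ds$ are comparable to $(|\xi|+|h|)^{p-2}$. So Taylor's formula gives, for $U\in\mathcal H_p$,
$$|\nabla U(\xi+h)-\nabla U(\xi)|\lesssim\psi_\xi(h),\qquad |U(\xi+h)-U(\xi)-\nabla U(\xi)\cdot h|\lesssim\varphi_\xi(h),\tag{2.3}$$
$$|\xi+h|^p-|\xi|^p-pJ(\xi)\cdot h\approx\varphi_\xi(h).\tag{2.4}$$
In particular, $(a^2+s^2)^{p/2}-a^p\approx\varphi_a(s)$.

The first lemma uses the perturbation argument of Schneider and Koldobsky; see [Ko].

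**Lemma 1.** *Let $F_\epsilon\in\mathcal H_p$ be jointly smooth in $(\epsilon,\xi)$ for $\epsilon$ near $0$ and $\xi\ne0$, with $F_0(\xi)=|\xi|^p$. For all sufficiently small $|\epsilon|$, every contraction $T$ of $L_p$ satisfies*
$$\int F_\epsilon(TX)\le\int F_\epsilon(X),\qquad X\in L_p(\mathbb C^n).$$

*Proof.* Let $p<2$. On the unit sphere of $\mathbb C^n$ consider the transform $\varrho\mapsto\int|\xi\cdot u|^p\varrho(u)\,du$. By the Funk–Hecke formula, it multiplies spherical harmonics of degree $2m$ by
$$c_{n,p}\,(-1)^m\frac{\Gamma(m-p/2)}{\Gamma(-p/2)\,\Gamma(m+n+p/2)},\qquad c_{n,p}>0.$$
These numbers are nonzero and their reciprocals grow polynomially. The transform is therefore an automorphism of the Fréchet space of smooth even functions. The preimage $\varrho_\epsilon$ of $F_\epsilon$ tends uniformly to a positive constant, so it is positive for small $|\epsilon|$. Averaging over $\xi\mapsto e^{i\alpha}\xi$ gives
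$$F_\epsilon(\xi)=c_p\int\Big|\sum_i\bar u_i\xi_i\Big|^p\varrho_\epsilon(u)\,du.$$
Now apply contractivity to each function $\sum_i\bar u_iX_i$.

Let $p>2$. For small $|\epsilon|$, the function $F_\epsilon$ is strictly convex, with positive definite Hessian off $0$. Write the Legendre transform of $F_\epsilon/p$ as $G_\epsilon/p'$. By the implicit function theorem, $G_\epsilon$ satisfies our hypotheses with exponent $p'<2$. Put $V=\nabla F_\epsilon(TX)/p\in L_{p'}(\mathbb C^n)$. The first case, applied to $T^*$, gives
$$\int\frac{F_\epsilon(TX)}p=\int\Big(TX\cdot V-\frac{G_\epsilon(V)}{p'}\Big)\le\int\Big(X\cdot T^*V-\frac{G_\epsilon(T^*V)}{p'}\Big)\le\int\frac{F_\epsilon(X)}p.\qquad\square$$

The case $\epsilon=0$ is the classical fact that $T$ is a contraction of $L_p(\mathbb C^n)$.

Fix a smooth $\chi:[0,\infty]\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. On $\mathbb C^2$ define
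$$\theta(x,y)=x\,\chi\Big(\frac{|y|}{|x|}\Big),\qquad W(x,y)=|(x,y)|^p\Big(1-\chi\Big(\frac{|y|}{4|x|}\Big)\Big),$$
both being zero at the origin. Then $W\in\mathcal H_p$. The map $\theta$ is Lipschitz and smooth off $0$, and $\theta(\lambda\xi)=\lambda\theta(\xi)$.

**Lemma 2.** *For every contraction $T$ of $L_p$ and every $X\in L_p(\mathbb C^2)$,*
$$\Big|\int W(X)-\int W(TX)\Big|+\int\varphi_{TX}\big(T\theta(X)-\theta(TX)\big)\lesssim\|X\|^p-\|TX\|^p.$$

*Proof.* For the first term apply Lemma 1 to $|\xi|^p\pm\epsilon W(\xi)$.

For the second, define on $\mathbb C^2\times\mathbb C$
$$\Theta(\xi,z)=\theta(\xi)\chi(|z|/|\xi|),\qquad F_\epsilon(\xi,z)=\big(|\xi|^2+|z-\epsilon\Theta(\xi,z)|^2\big)^{p/2}.$$
This family satisfies the hypotheses of Lemma 1. Fix $\epsilon\in(0,\frac12)$ for which its conclusion holds. We have $F_\epsilon(\xi,\epsilon\theta(\xi))=|\xi|^p$. Separating the cases $|z|\le|\xi|$ and $|z|>|\xi|$ shows that $|z-\epsilon\Theta(\xi,z)|\ge\frac13|z-\epsilon\theta(\xi)|$. Lemma 1, applied to $(X,\epsilon\theta(X))$, therefore gives
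$$\int\Big(|TX|^2+\frac{\epsilon^2}9|T\theta(X)-\theta(TX)|^2\Big)^{p/2}\le\|X\|^p.$$
Subtract $\|TX\|^p$ and use (2.4). $\square$

## 3. Lacunary products of resolvents

In §§3–6, $T_t=e^{-tA}$ is a contraction semigroup. Until stated otherwise, **$A$ is bounded and its spectrum lies in the open right half-plane**. No constant depends on this assumption. Differentiating $\|T_tX\|^p$ at $t=0$ gives
$$\int J(X)\cdot AX\ge0,\qquad X\in L_p(\mathbb C^n).\tag{3.1}$$

Fix $f\in L_p$, $N\in\mathbb N$, $t_0>0$ and $0<\delta\le\frac14$. Put $t_k=t_0\delta^k$ and $R_k=(1+t_kA)^{-1}$, which is a contraction. Define
$$x_{N+1}=f,\qquad x_k=R_kx_{k+1},\qquad d_k=x_{k+1}-x_k=t_kAx_k\qquad(0\le k\le N).$$
In this section constants are independent of $\delta$, $N$ and $t_0$.

**Proposition 3.** *For all sufficiently small $\delta$, depending only on $p$,*
$$\Big\|\max_k|x_k|\Big\|+\Big\|\Big(\sum_k|d_k|^2\Big)^{1/2}\Big\|\lesssim\|f\|.$$

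### 3.1. Adding a martingale

Let $\gamma_0,\dots,\gamma_N$ be independent symmetric random signs. Let $v_k\in L_p$ depend only on $\gamma_0,\dots,\gamma_{k-1}$. Define
$$y_0=0,\qquad y_{k+1}=y_k+\gamma_kv_k,\qquad X_k=(x_k,y_k),\qquad \Delta_k=X_{k+1}-X_k=(d_k,\gamma_kv_k),$$
$$w_k=t_kAv_k,\qquad z_k=t_kAy_k,\qquad Z_k=t_kAX_k=(d_k,z_k).$$
Then
$$z_0=0,\qquad z_{k+1}=\delta(z_k+\gamma_kw_k),\qquad R_k(X_k+Z_k)=X_k.\tag{3.2}$$
For a sequence $h=(h_k)$ write $[h]=\sum_{k=0}^N\mathbb E\int\varphi_{X_k}(h_k)$. We shall estimate the three finite quantities
$$Q=[\Delta],\qquad Y=\mathbb E\|y_{N+1}\|^p,\qquad D=\sum_{k=0}^N\mathbb E\big(\|X_k+Z_k\|^p-\|X_k\|^p\big).$$

**Lemma 4.** *For sufficiently small $\delta$, every $U\in\mathcal H_p$ and every $\eta>0$,*
$$\Big|\sum_{k=0}^N\mathbb E\int\nabla U(X_k)\cdot(0,z_k)\Big|\le C_U\,\delta\,(Q+[w]),\tag{3.3}$$
$$Q\lesssim\|f\|^p+Y+\delta[w],\tag{3.4}$$
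$$[Z]\lesssim D\le C\|f\|^p+\eta Q+C_\eta\big([d]+\delta Q+\delta[w]\big).\tag{3.5}$$

*Proof.* By (3.2) and (2.1),
$$\varphi_{X_{k+1}}(z_{k+1})\lesssim\delta\big(\varphi_{X_k}(z_k)+\varphi_{X_k}(w_k)+\varphi_{X_k}(\Delta_k)\big).$$
Summing and absorbing the first term gives
$$[z]\lesssim\delta(Q+[w]).\tag{3.6}$$

Let $b_k$ be the $k$th summand in (3.3), so $b_0=0$. Since $\gamma_k$ is independent of $(X_k,w_k)$,
$$b_{k+1}=\delta b_k+\delta\,\mathbb E\int\big(\nabla U(X_{k+1})-\nabla U(X_k)\big)\cdot(0,z_k+\gamma_kw_k).$$
By (2.3) and (2.2), $\sum|b_k|\le C_U\delta(Q+[z]+[w])$. With (3.6), this proves (3.3).

Summing (2.4) along $(X_k)$ gives
$$cQ+p\sum_k\mathbb E\int J(X_k)\cdot(d_k,0)\le\mathbb E\|X_{N+1}\|^p\lesssim\|f\|^p+Y.$$
Write $(d_k,0)=Z_k-(0,z_k)$. Use (3.1), and (3.3) with $U=|\cdot|^p$. Absorbing $\delta Q$ proves (3.4).

Put $e_k=\mathbb E\int J(X_k)\cdot Z_k\ge0$. By (2.4), $D\approx\sum e_k+[Z]$, which gives the first half of (3.5). For $k<N$ apply (3.1) to the reflected vector $X_k-\Delta_k=2X_k-X_{k+1}$:
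$$0\le\int J(X_k-\Delta_k)\cdot(2\delta Z_k-Z_{k+1}).$$
Add the expectation of this to $e_{k+1}=\mathbb E\int J(X_k+\Delta_k)\cdot Z_{k+1}$. By (2.3),
$$e_{k+1}\le2\delta e_k+C\,\mathbb E\int\psi_{X_k}(\Delta_k)\big(|Z_k|+|Z_{k+1}|\big).$$
Also $e_0\le\|x_0\|^{p-1}\|d_0\|\le2\|f\|^p$. Summing and using (2.2) gives
$$\sum e_k\le4\|f\|^p+\eta Q+C_\eta[Z].$$
Finally $[Z]\lesssim[d]+[z]$, and (3.6) completes the proof. $\square$

### 3.2. Proof of Proposition 3

Taking $v_k=0$ in (3.4) gives
$$\sum_k\int\varphi_{x_k}(d_k)\lesssim\|f\|^p.\tag{3.7}$$
Write $S=(\sum_k|d_k|^2)^{1/2}$ and $x^*=\max_{k\le N+1}|x_k|$.

**Step 1: the square function for $p>2$.** Take $v_0=0$ and $v_k=sd_{k-1}$, where $0<s\le1$. Then $w_k=sd_k-\delta v_k$ for $k\ge1$, so $[w]\lesssim Q$. For small $\delta$, (3.4) gives $Q\lesssim\|f\|^p+Y$, uniformly in $s$. Since $\varphi_a$ increases with $a$, (2.4) and (2.1) give
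$$Y\lesssim\sum_k\mathbb E\int\varphi_{y_k}(v_k)\le s\sum_{k=1}^N\mathbb E\int\varphi_{X_k}(\Delta_{k-1})\lesssim sQ\lesssim s(\|f\|^p+Y).$$
Fixing a small $s=s(p)$ gives $Y\lesssim\|f\|^p$. Khintchine's inequality and $\|d_N\|\le2\|f\|$ yield $\|S\|\lesssim\|f\|$.

**Step 2: the maximal function.** Now define recursively
$$v_k=R_k\,\theta(X_k+Z_k),\qquad r_k=v_k-\theta(X_k).$$
This is legitimate because $X_k$ and $Z_k$ involve only the $v_j$ and $\gamma_j$ with $j<k$. Apply Lemma 2 to the contraction $R_k$ and the vector $X_k+Z_k$. Together with (2.3) and $[Z]\lesssim D$, it gives
$$[r]+\sum_k\Big|\mathbb E\int\nabla W(X_k)\cdot Z_k\Big|\lesssim D.\tag{3.8}$$
Since $w_k=\theta(X_k+Z_k)-v_k$ and $\theta$ is Lipschitz, we have $|w_k|\lesssim|r_k|+|Z_k|$. Hence
$$[w]\lesssim D.\tag{3.9}$$

The main part of the martingale step does not change $W$. Indeed, put $\hat X_k=X_k+(0,\gamma_k\theta(X_k))$. At each point, either $\hat X_k=X_k$, or both vectors lie in the open cone $\{|y|<4|x|\}$, where $W$ vanishes. In both cases
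$$W(\hat X_k)=W(X_k),\qquad\nabla W(\hat X_k)=\nabla W(X_k),\qquad|\hat X_k|\approx|X_k|.$$
We have $X_{k+1}=\hat X_k+(d_k,\gamma_kr_k)$ and $W(X_0)=0$. Expanding at $\hat X_k$ by (2.3) and summing,
$$\mathbb E\int W(X_{N+1})\le\sum_k\mathbb E\int\nabla W(X_k)\cdot(d_k,0)+C([d]+[r])\lesssim D+\delta Q.$$
The last step uses (3.3), (3.8), (3.9) and $[d]\le[Z]$. Since $|y|^p\le W(x,y)+8^p|x|^p$, we get $Y\lesssim\|f\|^p+D+\delta Q$. Combined with (3.4), this gives, for small $\delta$,
$$Q+Y\le C_1(\|f\|^p+D),$$
where $C_1$ depends only on $p$. In (3.5) choose first $\eta=1/(4C_1)$ and then $\delta$ small. Using (3.9) and absorbing $D$, we obtain
$$Q+Y+D\lesssim\|f\|^p+[d].\tag{3.10}$$

If $p<2$, then $\varphi_{X_k}\le\varphi_{x_k}$, so $[d]\lesssim\|f\|^p$ by (3.7). If $p>2$, then $\varphi_{X_k}(d_k)\lesssim\varphi_{x_k}(d_k)+|y_k|^{p-2}|d_k|^2$. In that case (3.7), Step 1, Hölder's inequality and Doob's inequality for $(y_k)$ give
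$$[d]\lesssim\|f\|^p+Y^{1-2/p}\|f\|^2.$$
In both cases (3.10) implies $Q+Y+D\lesssim\|f\|^p$.

Where $|x_k|\ge|y_k|$, we have $x_k=\theta(X_k)=v_k-r_k$ and $|x_k|^p\approx\varphi_{X_k}(x_k)$. Consequently,
$$\max_{k\le N}|x_k|^p\le\max_k|y_k|^p+C\sum_k\big(\varphi_{X_k}(v_k)+\varphi_{X_k}(r_k)\big).$$
Integrate and use Doob's inequality. This gives $\|x^*\|^p\lesssim\|f\|^p+Y+Q+D\lesssim\|f\|^p$.

**Step 3: the square function for $p<2$.** We use Stein's argument [S2]. Since $|x_k|+|d_k|\le3x^*$, (3.7) gives $\int(x^*)^{p-2}S^2\lesssim\|f\|^p$. By Hölder's inequality and Step 2,
$$\int S^p\le\Big(\int(x^*)^{p-2}S^2\Big)^{p/2}\Big(\int(x^*)^p\Big)^{1-p/2}\lesssim\|f\|^p.\qquad\square$$

## 4. Vector-valued bounds

The *$\ell_2$-bound* of a sequence of operators is the norm of its diagonal action on $L_p(\ell_2)$. Put $T[h]=\int_0^\infty h(s)T_s\,ds$.

**Lemma 5.**

(a) *If $t_j>0$ and $|h_j|\le t_j^{-1}1_{[0,t_j]}$, then $(T[h_j])$ has $\ell_2$-bound at most $C_p$.*

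(b) *If $u\ge0$ and $|h_j|\le2^{-j}1_{[u2^j,(u+1)2^j]}$ for $j\in\mathbb Z$, then $(T[h_j])$ has $\ell_2$-bound at most $C_p\log(2+u)$.*

*Proof.* By duality assume $p>2$. It suffices to consider finite sequences $(g_j)$. Let $\rho\ge\frac12$ be a $B$-Lipschitz probability density on $\mathbb R/\mathbb Z=[0,1)$. Assume that either $B=0$, or $t_{j+1}\le t_j/K$ for all $j$, where $K=4(1+B)^2$. Let the $\tau_j$ be independent with density $\rho$, and put
$$s_j=t_j\tau_j,\qquad G=\Big(\sum|g_j|^2\Big)^{1/2},\qquad H=\Big(\sum|T_{s_j}g_j|^2\Big)^{1/2}.$$
We claim that, uniformly in $B$,
$$\mathbb E\|H\|^p\lesssim\|G\|^p.\tag{4.1}$$

Almost surely the $s_j$ are positive and distinct. Let $V(s)=(1_{\{s_j>s\}}T_{s_j-s}g_j)_j$. As $s$ decreases from $\infty$ to $0$, the norm of $V(s)$ can increase only at the times $s_k$, when the coordinate $g_k$ is inserted. Thus
$$\|H\|^p\lesssim\sum_k\int\big(|V(s_k)|^{p-2}|g_k|^2+|g_k|^p\big).$$

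Condition on $s_k=s$. For $j\ne k$ with $t_j>s$, put $\tau_j'=\tau_j-s/t_j \bmod 1$. These variables are independent, with densities at most $(1+2Bs/t_j)\rho$. Moreover $|V(s)|^2\le\sum|T_{t_j\tau_j'}g_j|^2$, the sum being over these $j$. Therefore, pointwise on $\Omega$,
$$\mathbb E\big(|V(s_k)|^{p-2}\,\big|\,s_k=s\big)\le\Pi_k(s)\,\mathbb EH^{p-2},\qquad\Pi_k(s)=\prod_{j\ne k,\ t_j>s}\Big(1+\frac{2Bs}{t_j}\Big).$$

If $B=0$, then $\Pi_k=1$. Otherwise let $i\ge k$ be the last index with $t_i>s$. The factors with $j<i$ have product at most $\exp(2B/(K-1))\le e$. The factor with $j=i$ is at most $1+2B$. It occurs only if $s_k<t_{k+1}$, an event of probability at most $(1+B)/K$. So $\mathbb E\Pi_k(s_k)\le2e$. It follows that
$$\mathbb E\|H\|^p\lesssim\mathbb E\int H^{p-2}G^2+\|G\|^p,$$
and Hölder's inequality proves (4.1).

By Minkowski's inequality, (4.1) bounds $(T[h_j])$ whenever
$$|h_j(s)|\le8t_j^{-1}\rho(s/t_j)1_{[0,t_j]}(s).$$
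Taking $\rho=1$ proves (a).

For (b), take $t_j=(u+1)2^j$. Let $\rho$ be the average of $1$ and the periodized triangular probability density with centre $0$ and half-width $2/(u+1)$. Then $\rho\ge(u+1)/8$ on $[u/(u+1),1]$, and $B\lesssim(u+1)^2$. Split the indices into $O(\log(2+u))$ residue classes, each $K$-lacunary, and list each class in decreasing order. $\square$

Two consequences follow by cutting exponential kernels into intervals.

* **(R1)** For $\operatorname{Re}\lambda>0$ and any $t_j>0$, the sequence $(\lambda(\lambda+t_jA)^{-1})_j$ has $\ell_2$-bound $\lesssim|\lambda|/\operatorname{Re}\lambda$. Indeed, cut the $j$th kernel at the multiples of $t_j/\operatorname{Re}\lambda$. By (a), the $n$th pieces contribute $\lesssim ne^{-n}|\lambda|/\operatorname{Re}\lambda$.
* **(R2)** The sequence $(T_{u2^j}(1+2^jA)^{-1})_{j\in\mathbb Z}$ has $\ell_2$-bound $\lesssim\sum_{n\geq 0}e^{-n}\log(2+u+n)\lesssim\log(2+u)$, by (b).

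## 5. Proof of Theorem B

Fix $\delta=2^{-L}$, with $L\in\mathbb N$, small enough for Proposition 3 at both $p$ and $p'$. Put
$$m(z)=\prod_{j\ge0}(1+\delta^jz)^{-1},\qquad\kappa(z)=zm(z).$$
On each $\Sigma_\sigma$ with $\sigma<\pi$, the function $m$ is bounded, is $1+O(|z|)$ at $0$, and is $O(|z|^{-2})$ at infinity. So $\kappa\in H_0^\infty(\Sigma_\sigma)$. Each $m(tA)$ is a contraction.

Apply Proposition 3 to $m(t_{N+1}A)f$. Then $x_k=m(t_kA)f$ and $d_k=\kappa(t_kA)f$. Since $t_0$ and $N$ are arbitrary, we obtain, for all $t>0$,
$$\Big\|\sup_{k\in\mathbb Z}|m(t\delta^kA)f|\Big\|+\Big\|\Big(\sum_{k\in\mathbb Z}|\kappa(t\delta^kA)f|^2\Big)^{1/2}\Big\|\lesssim\|f\|.\tag{5.1}$$
The same holds for $A^*$ on $L_{p'}$.

We conclude by the usual square function argument [CDMY]. Write $\kappa_t(z)=\kappa(tz)$ and $c=\int_0^\infty\kappa(t)^3\,dt/t>0$. For $\phi\in H_0^\infty(\Sigma_\sigma)$,
$$c\langle\phi(A)f,g\rangle=\int_\delta^1\sum_{k\in\mathbb Z}\big\langle(\phi\kappa_{t\delta^k})(A)\,\kappa_{t\delta^k}(A)f,\ \kappa_{t\delta^k}(A)^*g\big\rangle\frac{dt}t.$$
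For $\pi/2<\nu<\sigma$,
$$(\phi\kappa_t)(A)=\frac1{2\pi i}\int_{\partial\Sigma_\nu}\phi(z/t)\kappa(z)\,z(z-tA)^{-1}\frac{dz}z.$$
By (R1) with $\lambda=-z$, the sequence $((\phi\kappa_{t\delta^k})(A))_k$ has $\ell_2$-bound at most $C_{p,\sigma}\|\phi\|_\infty$. The Cauchy–Schwarz and Hölder inequalities and (5.1) now give the required estimate.

For a general generator, use the Yosida approximations $A_\epsilon=\epsilon+A(1+\epsilon A)^{-1}$. They satisfy our standing assumption, and $e^{-tA_\epsilon}\to e^{-tA}$ strongly. Their resolvents converge strongly in the open left half-plane. By dominated convergence, $\phi(A_\epsilon)\to\phi(A)$ strongly. $\square$

Apply Theorem B to finite sums $\sum_j\pm\zeta(2^jz)$ and use Khintchine's inequality. This gives
$$\Big\|\Big(\sum_{j\in\mathbb Z}|\zeta(2^jA)f|^2\Big)^{1/2}\Big\|\le C_{p,\zeta}\|f\|,\qquad\zeta\in H_0^\infty(\Sigma_{3\pi/4}).\tag{5.2}$$

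## 6. Proof of Theorem A

**The maximal inequality for semigroups.** Assume first the standing assumption of §3. Put
$$\beta(z)=\frac{1+4z}{(1+z)^4},\qquad\zeta(z)=\frac{(1+z)^3}{z}\big(\beta(z)-\beta(2z)\big).$$
Both $\zeta$ and $\beta-m$ belong to $H_0^\infty(\Sigma_{3\pi/4})$. By (5.2), and (5.1) with $t=1,2,\dots,2^{L-1}$,
$$\Big\|\sup_{k\in\mathbb Z}|\beta(2^kA)f|\Big\|\lesssim\|f\|.\tag{6.1}$$

For $u\ge0$ define
$$G_j(u)=T_{u2^j}(1+2^jA)^{-3}\zeta(2^jA)f.$$
With $R=(1+2^jA)^{-1}$ and $i=0,1,2$, we have
$$G_j^{(i)}(u)=T_{u2^j}R\,(R-I)^iR^{2-i}\zeta(2^jA)f.$$
So (R2) and (5.2) give
$$\Big\|\sup_j|G_j^{(i)}(u)|\Big\|\lesssim\log(2+u)\|f\|.\tag{6.2}$$
For $l\ge1$, scalar functions satisfy $\sup_{[0,2^l]}|G|^p\lesssim\int_0^{2^l}(|G|^p+|G'|^p)$. Hence
$$\Big\|\sup_j\sup_{u\le2^l}|G_j(u)|\Big\|\lesssim l\,2^{l/p}\|f\|.\tag{6.3}$$

By construction, $-G_j'(0)=\beta(2^jA)f-\beta(2^{j+1}A)f$. These terms sum to $f$ over $j\in\mathbb Z$, and to $\beta(2^kA)f$ over $j\ge k$. For $2^{k-1}<t\le2^k$ and $u_j=2^{-j}t$, it follows that
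$$\mathcal M_tf-\beta(2^kA)f=\sum_{j<k}\frac{G_j(0)-G_j(u_j)}{u_j}+\sum_{j\ge k}\Big(\frac{G_j(0)-G_j(u_j)}{u_j}+G_j'(0)\Big).$$
Uniformly in $t$, the modulus of the right side is at most
$$\sum_{l\ge1}2^{2-l}\sup_j\sup_{u\le2^l}|G_j(u)|+\sum_{l\ge0}\int_0^{2^{-l}}\sup_j|G_j''(u)|\,du.$$
Since $p>1$, (6.1)–(6.3) give $\|\sup_t|\mathcal M_tf|\|\lesssim\|f\|$.

For a general semigroup, the approximation in §5 gives this estimate for each finite set of times, and hence for all rational times. The averages have a version continuous in $t>0$, so the full estimate follows.

**The maximal inequality for one contraction.** We use the suspension of Bhat and Skeide [BS]. On $L_p([0,1)\times\Omega)$ define the contraction $C_0$-semigroup
$$(S_sF)(u)=T^{\lfloor u+s\rfloor}F(u+s-\lfloor u+s\rfloor).$$
For $F(u)\equiv f$,
$$\frac1n\int_0^n(S_sF)(u)\,ds=M_n(T)f+\frac un(T^nf-f).$$
Since $\sum_n\|(T^nf-f)/n\|^p\lesssim\|f\|^p$, the discrete inequality follows.

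**Convergence.** By the Banach principle it suffices to treat dense classes. The space $\ker(I-T)+\operatorname{ran}(I-T)$ is dense by reflexivity. The summability just noted gives $M_n(T)(I-T)g=(g-T^ng)/n\to0$ almost everywhere.

For a semigroup and $g\in D(A)$, we have $|T_tg-T_ng|\le\int_n^t|T_sAg|\,ds$ when $t\ge n$. Taking $n=0$ gives $\mathcal M_tg\to g$ almost everywhere as $t\to0$. The same estimate shows that $\sup_{n\le t\le n+1}|T_tg|$ is bounded in $L_p$, uniformly in $n$. Hence $\mathcal M_tAg=(g-T_tg)/t\to0$ almost everywhere as $t\to\infty$. Both $D(A)$ and $\ker A+\operatorname{ran}A$ are dense. $\square$

## 7. Proof of Corollary C

We follow the summation by parts of [S1] and the polynomial localization of [PR]. Constants may depend on $T$. Fix $i$ and put
$$S=\bar\xi_iT,\qquad A=I-S,\qquad P_i=\prod_{j\ne i}(I-\bar\xi_jT),\qquad u_k=kS^{k-1}AP_i^2f.$$
Then $e^{-tA}$ is a contraction semigroup, and
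$$S^nP_i^2f=M_n(S)P_i^2f-\frac1n\sum_{k=1}^nu_k.$$
Theorem A controls the first term.

By (1.1), $kS^{k-1}AP_i$ is uniformly bounded. Splitting the power in two shows the same for $k^2S^{k-1}(AP_i)^2$. Thus $S^{k-1}(1+kA)^2P_i^2$ is uniformly bounded. For $2^j\le k<2^{j+1}$, we obtain
$$\|u_k\|\lesssim\|kA(1+kA)^{-2}f\|\lesssim\|2^jA(1+2^jA)^{-2}f\|.$$
By Jensen's inequality, (5.2) and $p>2$,
$$\Big\|\sup_n\frac1n\sum_{k\le n}|u_k|\Big\|^p\le\sum_k\frac{\|u_k\|^p}k\lesssim\sum_j\|2^jA(1+2^jA)^{-2}f\|^p\lesssim\|f\|^p.$$
So $\|\sup_n|T^nP_i^2f|\|\lesssim\|f\|$ for each $i$. The polynomials defining the $P_i^2$ have no common zero. Therefore $I=\sum_iP_i^2a_i(T)$ for suitable polynomials $a_i$, and the result follows. $\square$

## 8. Proof of Theorem D

By duality assume $p>2$.

**A building block.** Let $h_n$, $n\ge1$, be the real $L_2$-normalized Haar function of $(2^{-n},2^{1-n}]$. Put $c_n(g)=\int_0^1gh_n$ and $Pg=\int_0^1g$. For $0<r<1$ and $L\in\mathbb N$ define
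$$Kg=\frac rL\sum_{n\ge1}\sum_{l=1}^Lc_{n+l}(g)h_n.$$
Then $K$ is real, $KP=PK=0$, and $\|K\|_{2\to2}\le r$. We have
$$\Big\|\sum c_n(g)h_n\Big\|^p=\sum|c_n(g)|^p2^{n(p/2-1)}\le\|g\|^p.$$
So the shift by $l$ has norm at most $2^{-l(1/2-1/p)}$ on $L_p$, and $\|K\|\le C_p/L$.

We claim that *$P+K$ is a contraction of $L_p$ when $L$ is large, depending on $r$.* Put $\Phi(u)=|1+u|^p-1-p\operatorname{Re}u$. By homogeneity and continuity, it suffices to show that $\int\Phi(Kg)\le\int\Phi(g)$ when $Pg=0$.

We have $\Phi(u)\approx|u|^2+|u|^p$. The quadratic part of $\Phi$ at $0$ is
$$q(u)=\tfrac p2\big((p-1)(\operatorname{Re}u)^2+(\operatorname{Im}u)^2\big).$$
Fix $\alpha>1$ with $\alpha^3r^2<1$. Then $\Phi(u)\le\alpha q(u)+C_r|u|^p$. Also $q\le\alpha\Phi$ outside some annulus $\tau\le|u|\le1/\tau$. Let $E=\{\tau\le|g|\le1/\tau\}$, $g''=g1_E$ and $g'=g-g''$. Since $K$ is real,
$$\int q(Kg')\le r^2\int q(g')\le\alpha r^2\int\Phi(g).$$
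Moreover,
$$\sum_n|c_n(g'')|\le\tau^{-1}\sum_n2^{n/2}\min(|E|,2^{-n})\le C_r|E|^{1/2}.$$
Young's convolution inequality gives $\|Kg''\|_2^2\le C_r|E|/L\le(C_r/L)\int\Phi(g)$. Using $q(a+b)\le\alpha q(a)+C_rq(b)$ and $\|K\|\le C_p/L$, we conclude that
$$\int\Phi(Kg)\le(\alpha^3r^2+C_r/L)\int\Phi(g).$$
This proves the claim.

For $r=1-1/n$, $n\ge2$, choose such an $L\ge n$ with $\|K\|\le\frac12$, and put $B_n=I-P-K$. Then $e^{-tB_n}$ is a contraction that fixes the constants. The range of $B_n$ consists of functions of mean zero, so $\|B_ne^{-tB_n}\|\le2e^{-t/2}$.

For $\vartheta>0$, the vectors $\sum_{j\le M}e^{ij\vartheta/L}h_j$, with $M\to\infty$, show that $B_n$ has on $L_2$ the approximate eigenvalue
$$\lambda_{n,\vartheta}=1-\frac rL\sum_{l=1}^Le^{il\vartheta/L}\ \xrightarrow[n\to\infty]{}\ 1-\frac{e^{i\vartheta}-1}{i\vartheta}=-\frac{i\vartheta}2+O(\vartheta^2).$$
The ratios $|\lambda_{n,\vartheta}|/\operatorname{Re}\lambda_{n,\vartheta}$ are therefore unbounded. Taking $s=1/\operatorname{Re}\lambda_{n,\vartheta}$ gives
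$$\sup_n\sup_{s>0}\|sB_ne^{-sB_n}\|_{2\to2}=\infty.\tag{8.1}$$

**The semigroup.** Choose a sequence $(n_k)_{k\geq 1}$ in which each $n\ge2$ occurs infinitely often. On $L_p([0,1]^{\mathbb N})\cong L_p[0,1]$ define
$$T_t=\bigotimes_{k\ge1}\exp(-t2^kB_{n_k}),$$
first on functions of finitely many coordinates. By Fubini's theorem this extends to a contraction $C_0$-semigroup $e^{-tB}$. It is bounded analytic, because
$$\|tBT_t\|\le\sum_k2t2^ke^{-t2^k/2}\le C.$$

Put $A=B+I$, and suppose that $A$ has maximal regularity. By Weis's theorem [W1], the families $\{e^{-tA}\}$ and $\{tAe^{-tA}\}$ are $R$-bounded. On $L_p$, this implies that all sequences from $\{tBT_t:0<t\le1\}$ have a common $\ell_2$-bound $C_0$.

Fix $n$, $s>0$ and $g\in L_p[0,1]$. Choose $M$ indices $k$ with $n_k=n$ and $2^k\ge s$. Test the bound at the times $s2^{-k}$ on the functions $g(\omega_k)$. With $\tilde g=sB_ne^{-sB_n}g$, it reads
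$$\Big\|\Big(\frac1M\sum_k|\tilde g(\omega_k)|^2\Big)^{1/2}\Big\|\le C_0\Big\|\Big(\frac1M\sum_k|g(\omega_k)|^2\Big)^{1/2}\Big\|.$$
As $M\to\infty$, the law of large numbers in $L_{p/2}$ gives $\|\tilde g\|_2\le C_0\|g\|_2$. This contradicts (8.1).

Finally, a bounded $H^\infty$-calculus of angle less than $\pi/2$ on $L_p$ implies maximal regularity [HNVW, Chapter 17]. By Theorem B, the $H^\infty$-angle of $A$ is therefore exactly $\pi/2$. $\square$
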